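\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}
\newcommand{\ord}{{\rm ord}}
\newcommand{\mld}{{\rm mld}}
\newcommand{\hvol}{\widehat{\rm vol}}
\begin{document}
\bigbreak\centerline{\bf Differential Forms and the Termination of Flips}
\centerline{\bf in the Absence of a Calabi-Yau Direction}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigbreak\noindent{\sc Abstract.} We prove, in every dimension, that
every minimal model program of a complex projective ${\mathbb
Q}$-factorial klt pair $(X,B)$ terminates, provided there is no nonzero
movable curve class on which $K_X$ and $B$ vanish and for which the
tangent sheaf of $X$ is semistable. Neither $K_X+B$ nor $B$ has to be
big, $K_X+B$ need not be pseudo-effective, and the extremal rays may be
chosen arbitrarily. The theorem covers, for example, all projective
manifolds whose anticanonical class or tangent bundle is big.

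\bigbreak\centerline{\bf Table of Contents}

\medbreak\noindent\S1. Techniques of Local Volumes and Minimal Log Discrepancies

\smallbreak\noindent\S2. Reduction of the Hypothesis to a Bigness Condition

\smallbreak\noindent\S3. Shifts of Vanishing Orders and Their Control by Differential Forms

\smallbreak\noindent\S4. A Uniform Lower Bound for Local Volumes

\smallbreak\noindent\S5. Insertion of an Ample Twist

\smallbreak\noindent\S6. Termination and Finiteness

\smallbreak\noindent\S7. Varieties Without a Calabi-Yau Direction

\smallbreak\noindent\S8. Remark on the Remaining Case

\bigbreak Siu's analytic approach to the finite generation of the
canonical ring [Siu 2006] and the algebraic proof in
[Birkar-Cascini-Hacon-McKernan 2010] both depend on a small amount of
ampleness split off from a big divisor. In \S9 of his notes Siu asks
whether one can do without bigness by inserting an ample twist and
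removing it afterwards. For the existence of good minimal models the
bigness assumption has recently been removed ([OpenAI 2026a], [OpenAI
2026b]). It has not been removed from the termination conjecture, which
says that the minimal model program stops no matter how the extremal
rays are chosen.

\medbreak The obstacle is the one which Siu describes. A program for
$K_X+B$ need not be a program for $K_X+B+\varepsilon H$ with $H$ ample,
because the admissible $\varepsilon$ may shrink from one step to the
next. We show that it can shrink to zero only when $X$ resembles a
Calabi-Yau variety in the following sense.

\bigbreak\noindent{\it Definition.} Let $X$ be a normal ${\mathbb
Q}$-factorial complex projective variety and $B$ an effective ${\mathbb
Q}$-divisor. A {\it Calabi-Yau direction} of $(X,B)$ is a nonzero
movable class $\alpha\in N_1(X)_{\mathbb R}$ such that
$$K_X\cdot\alpha=B\cdot\alpha=0$$
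and $c_1({\mathcal F})\cdot\alpha\leq 0$ for every nonzero coherent
subsheaf ${\mathcal F}$ of the reflexive cotangent sheaf
$\Omega^{[1]}_X$. Given $K_X\cdot\alpha=0$, the last condition says
that the tangent sheaf is $\alpha$-semistable.

\bigbreak\noindent{\it Main Theorem.} Let $(X,B)$ be a complex
projective ${\mathbb Q}$-factorial klt pair with rational boundary
which has no Calabi-Yau direction. Then the following hold.
\begin{itemize}
\item[(i)] There is a positive integer $N$ such that $ND$ is Cartier
for every Weil divisor $D$ on every variety which occurs in a
$(K_X+B)$-minimal model program.
\item[(ii)] For every ample divisor $H$ on $X$ there is
$\varepsilon>0$ such that every extremal ray contracted birationally in
such a program is also negative for the transform of
$K_X+B+\varepsilon H$.
\item[(iii)] Every $(K_X+B)$-minimal model program terminates.
Moreover, there are only finitely many such programs.
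\end{itemize}

\medbreak Thus an infinite sequence of flips, if one exists, forces the
tangent sheaf to be semistable of slope zero for some nonzero movable
class. The hypothesis is satisfied when $aK_X+bB$ is big for some real
numbers $a,b$ of either sign. It is also satisfied by a manifold with
big tangent bundle, and by a manifold fibered over one of general type
if the general fiber has big anticanonical class (see \S7).

\medbreak The closest earlier work is the following. Han, Qi and Zhuang
bounded the local volumes, and with them the Cartier indices, along any
program with big boundary or big adjoint divisor [Han-Qi-Zhuang 2025];
see also [Xu-Zhuang 2026, \S4]. Termination for big boundaries, which
includes the general type case, is proved in [Hashizume 2026]. Without
bigness, termination is known for fourfolds [OpenAI 2026c] and for
programs with scaling [Hacon-Wang 2026]. Certain uniruled pairs are
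treated by means of foliations and difficulty functions in
[arXiv:2612.30994]. By [Birkar 2007] and the ascending chain condition
for log canonical thresholds, termination for effective pairs follows
from termination in lower dimensions. So the case which blocks an
induction is the one where $K_X+B$ is not pseudo-effective. For a
manifold without boundary, all the new cases of the Main Theorem are of
this kind.

\medbreak The use of local volumes in \S4 is the idea of Han, Qi and
Zhuang. The cycle count in \S6 is the argument of [Shokurov 2004]. The
new component is the estimate of \S3, by which differential forms take
over the r\^ole of the big boundary, together with the duality of \S2,
which determines when there are enough such forms. Parts (ii) and (iii)
use the lower semicontinuity of minimal log discrepancies, proved in
the recent preprint [Landi 2026]. Part (i) does not use it.

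\medbreak The paper is organized as follows. The results which we quote
are stated in \S1. In \S2 the absence of a Calabi-Yau direction is
converted into the existence of a big divisor built from $K_X$, $B$ and
divisors of differential forms. In \S3 we bound the change in the
vanishing orders of such a divisor along a program. Parts (i), (ii) and
(iii) are then proved in \S4, \S5 and \S6 respectively. Examples are
given in \S7. We do not prove the termination conjecture in full, and
\S8 says what is left.

\bigbreak\noindent{\it Notations.} All varieties are defined over
${\mathbb C}$, and $n=\dim X\geq 2$, the case of curves being trivial.
Terminology is that of [Koll\'ar-Mori 1998]. For a prime divisor $E$
over $X$, the log discrepancy is $A_{X,B}(E)$, and $A_X=A_{X,0}$. For a
${\mathbb Q}$-Cartier divisor $D$, the coefficient of $E$ in the
pullback of $D$ is $\ord_E(D)$. Thus
$A_{X,B}(E)=A_X(E)-\ord_E(B)$. For a proper irreducible subvariety $V$,
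possibly a point, $\mld(V;X,B)$ is the minimum of $A_{X,B}(E)$ over all
$E$ whose center is exactly $V$. The sheaf $\Omega^{[p]}_X$ is the
double dual of $\Omega^p_X$. A class in $N_1(X)_{\mathbb R}$ is {\it
movable} if it is nonnegative on every effective divisor. A {\it
birational contraction} is a birational map whose inverse contracts no
divisor.

\bigbreak

\bigbreak\noindent{\bf \S1. Techniques of Local Volumes and Minimal Log
Discrepancies}

\bigbreak\noindent(1.1) {\it Steps of a Program.} Let $(Y,B_Y)$ be a
projective ${\mathbb Q}$-factorial klt pair. Let $R$ be a
$(K_Y+B_Y)$-negative extremal ray whose contraction $f:Y\to Z$ is
birational. The {\it step} defined by $R$ is the map $Y\dashrightarrow
Y'$, where $Y'=Z$ if $f$ is divisorial and $Y'\to Z$ is the flip if $f$
is small. Let $B_{Y'}$ be the transform of $B_Y$. Let $\Sigma\subset Z$
be the set over which $f$ is not an isomorphism, and let $F\subset Y$
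and $F'\subset Y'$ be its inverse images. The following facts are
standard [Koll\'ar-Mori 1998, 3.7 and 3.36--3.38].
\begin{itemize}
\item[(a)] $Y'$ is projective and ${\mathbb Q}$-factorial, and the step
restricts to an isomorphism $Y-F\cong Y'-F'$. A divisorial step lowers
the Picard number and a flip preserves it.
\item[(b)] A ${\mathbb Q}$-divisor $D$ on $Y$ with $D\cdot R=0$ is
${\mathbb Q}$-linearly equivalent to the pullback of a ${\mathbb
Q}$-Cartier divisor on $Z$.
\item[(c)] $A_{Y',B_{Y'}}(E)\geq A_{Y,B_Y}(E)$ for every $E$. The
inequality is strict if the center of $E$ on $Z$ lies in $\Sigma$.
\end{itemize}
A {\it program} is a finite or infinite sequence of steps. It is
determined by the rays which are chosen.

\bigbreak\noindent(1.2) {\it Definition of Local Volume.} Let $y$ be a
closed point of an $n$-dimensional klt variety $Y$. For a prime divisor
$E$ over $Y$ with center $y$, put
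$${\mathfrak a}_k(E)=\left\{g\in{\mathcal O}_{Y,y}:\ord_E(g)\geq k\right\},
\qquad{\rm vol}(E)=\limsup_{k\to\infty}
\frac{\dim_{\mathbb C}{\mathcal O}_{Y,y}/{\mathfrak a}_k(E)}{k^n/n!}.$$
The {\it local volume} $\hvol(y,Y)$ is the infimum of $A_Y(E)^n\,{\rm
vol}(E)$ over all such $E$. It was introduced in [Li 2018] as an
infimum over all real valuations centered at $y$. The two infima agree
by [Li-Xu 2020].

\bigbreak\noindent(1.3) {\it Theorem (Xu-Zhuang on Cartier Indices).}
The Cartier index at $y$ of a ${\mathbb Q}$-Cartier Weil divisor on $Y$
is at most $n^n/\hvol(y,Y)$.

\medbreak This is the finite degree formula [Xu-Zhuang 2021, Theorem
1.3] applied to the index-one cover, whose local volume is at most
$n^n$ by [Liu-Xu 2019].

\bigbreak\noindent(1.4) {\it Theorem (Extension of Forms).} If $Y$ is a
quasi-projective klt variety, then every section of $\Omega_Y^{[p]}$
pulls back to a regular $p$-form on every log resolution of $Y$
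[Greb-Kebekus-Kov\'acs-Peternell 2011, Theorem 1.4].

\bigbreak\noindent(1.5) {\it Theorem (Ambro and Landi on Minimal Log
Discrepancies).} Let $(Y,B_Y)$ be an $n$-dimensional klt pair.
\begin{itemize}
\item[(a)] If $V$ is a proper irreducible subvariety, then
$$\mld(y;Y,B_Y)=\mld(V;Y,B_Y)+\dim V$$ for a general closed point
$y\in V$ [Ambro 1999].
\item[(b)] For every real $c$, the set of closed points $y$ with
$\mld(y;Y,B_Y)\leq c$ is Zariski closed [Landi 2026, Theorem 1.1].
\end{itemize}
The value at a general point of $Y$ is $n$. So (b) implies that
$\mld(y;Y,B_Y)\leq n$ at every closed point.

\bigbreak We also need the following well-known consequence of Skoda's
integrability lemma.

\bigbreak\noindent(1.6) {\it Lemma.} Let $(X,B)$ be a projective
${\mathbb Q}$-factorial klt pair.
\begin{itemize}
\item[(a)] For every ${\mathbb Q}$-divisor $G$ there is a constant $C$
with $|\ord_E(G)|\leq C A_{X,B}(E)$ for all $E$.
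\item[(b)] For every very ample divisor $H$ there is a constant $C$
with $\ord_E(G)\leq Cm\,A_{X,B}(E)$ for all $E$, all $m\geq 1$ and all
$G\in|mH|$.
\end{itemize}

\medbreak\noindent{\it Proof.} Take a projective log resolution
$\pi:\tilde X\to X$ and write $K_{\tilde X}+\tilde B=\pi^*(K_X+B)$.
There are $0<\delta<1$ and a reduced simple normal crossing divisor $S$
with $\tilde B\leq(1-\delta)S$. Since $\ord_E(S)\leq A_{\tilde X}(E)$,
we have $A_{X,B}\geq\delta A_{\tilde X}$.

Let $\tilde H$ be very ample on $\tilde X$ and let $G$ be effective.
The multiplicity of $\pi^*G$ at any point is at most
$M=\pi^*G\cdot\tilde H^{n-1}$. Skoda's lemma [Lazarsfeld 2004,
Proposition 9.5.13] gives
$$\ord_E(G)\leq M A_{\tilde X}(E)\leq\frac{M}{\delta}\,A_{X,B}(E).$$
This proves (b). To get (a), write $G$ as a difference of effective
divisors. Q.E.D.

\bigbreak

\bigbreak\noindent{\bf \S2. Reduction of the Hypothesis to a Bigness
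Condition}

\bigbreak\noindent(2.1) {\it Definition of Form Divisors.} A Weil
divisor $D$ on a normal variety $X$ is a {\it form divisor} if there is
a nonzero rational $p$-form $\eta$, with $1\leq p\leq n$, such that
$\eta/g$ is regular at the generic point of every prime divisor of $X$,
where $g$ is a local equation of $D$ at that point. The divisor $D$
need not be effective.

\medbreak If ${\mathcal F}\subset\Omega_X^{[1]}$ is coherent of rank
$p\geq 1$, then $c_1({\mathcal F})$ is represented by a form divisor.
Indeed, $\det{\mathcal F}$ injects into $\Omega^{[p]}_X$. We take for
$\eta$ a nonzero rational section of $\det{\mathcal F}$ and for $D$ the
divisor of that section.

\medbreak If $\varphi:X\dashrightarrow Y$ is a birational contraction,
then $\varphi_*D$ is again a form divisor, for the same $\eta$. The
reason is that the local ring of each prime divisor of $Y$ is the local
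ring of a prime divisor of $X$.

\bigbreak\noindent(2.2) {\it Lemma.} Suppose $(X,B)$ has no Calabi-Yau
direction. Then it satisfies the following condition.
\begin{itemize}
\item[$(*)$] There are rational numbers $a,b$, finitely many form
divisors $D_j$ and rational numbers $c_j\geq 0$ such that
$aK_X+bB+\sum_jc_jD_j$ is big.
\end{itemize}

\medbreak\noindent{\it Proof.} Let ${\mathcal C}\subset N^1(X)_{\mathbb
R}$ be the convex cone generated by $\pm K_X$, $\pm B$ and the classes
$c_1({\mathcal F})$ of all nonzero coherent ${\mathcal
F}\subset\Omega_X^{[1]}$. Suppose ${\mathcal C}$ contains no big class.
The big classes form a nonempty open convex cone. By the separation
theorem there is a nonzero $\alpha\in N_1(X)_{\mathbb R}$ which is
nonnegative on the big classes and nonpositive on ${\mathcal C}$. The
first property makes $\alpha$ movable. The second makes it a Calabi-Yau
direction, contrary to the assumption.

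So some finite combination as in $(*)$, with real coefficients, is big.
Bigness is an open condition, so the coefficients can be chosen
rational. Q.E.D.

\bigbreak\noindent(2.3) {\it Remark.} The proof of the Main Theorem
uses only $(*)$. The push-forward of a big divisor under a birational
contraction is big. Hence by (2.1) every pair which occurs in a program
of $(X,B)$ inherits $(*)$.

\bigbreak

\bigbreak\noindent{\bf \S3. Shifts of Vanishing Orders and Their
Control by Differential Forms}

\bigbreak From now on $(X,B)$ is a fixed projective ${\mathbb
Q}$-factorial klt pair with rational boundary.

\bigbreak\noindent(3.1) {\it Dominated Models.} A {\it dominated model}
is a birational contraction $\varphi:X\dashrightarrow Y$ to a normal
projective ${\mathbb Q}$-factorial variety such that, with
$B_Y=\varphi_*B$, we have $A_{X,B}\leq A_{Y,B_Y}$. Since $B_Y$ is
effective, it follows that
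$$0<A_{X,B}(E)\leq A_{Y,B_Y}(E)\leq A_Y(E)\leqno{(3.1.1)}$$
for all $E$. In particular $Y$ is klt. By (1.1), every variety which
occurs in a program of $(X,B)$ is a dominated model.

\bigbreak\noindent(3.2) {\it Definition of Shifts and of Controlled
Divisors.} For a ${\mathbb Q}$-divisor $D$ on $X$, a dominated model
$Y$ and a prime divisor $E$ over $X$, the {\it shift} is
$$s_{Y,E}(D)=\ord_E(\varphi_*D)-\ord_E(D).$$
The first order is computed on $Y$ and the second on $X$. The shift is
linear in $D$ and vanishes on principal divisors. We call $D$ {\it
controlled} if there is a constant $C$, independent of $Y$ and $E$,
such that
$$s_{Y,E}(D)\leq C A_Y(E).$$
The controlled divisors are closed under nonnegative rational linear
combinations and under ${\mathbb Q}$-linear equivalence.

\medbreak Our aim is to show that an ample divisor is controlled. A
priori its transform could become more and more singular as the program
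goes on. The idea is that this cannot happen to the divisor of a
differential form. A form has an intrinsic logarithmic order along $E$
which does not refer to any model, and on a klt model this order bounds
the order of the divisor.

\bigbreak\noindent(3.3) {\it Lemma.} The divisors $\pm K_X$ and $\pm B$
are controlled. So is $-G$ for every effective ${\mathbb Q}$-divisor
$G$.

\medbreak\noindent{\it Proof.} Since $\varphi_*G$ is effective, (1.6)
and (3.1.1) give
$$s_{Y,E}(-G)\leq\ord_E(G)\leq C A_{X,B}(E)\leq C A_Y(E).$$
In particular $-B$ is controlled. Next,
$$s_{Y,E}(B)\leq\ord_E(B_Y)=A_Y(E)-A_{Y,B_Y}(E)\leq A_Y(E).$$
Finally, define $K_X$ and $K_Y$ by the same rational $n$-form, so that
$K_Y=\varphi_*K_X$. By the definition of log discrepancies,
$$s_{Y,E}(K_X+B)=A_{X,B}(E)-A_{Y,B_Y}(E).\leqno{(3.3.1)}$$
This lies between $-A_Y(E)$ and $0$. So $\pm(K_X+B)$ are controlled,
and hence so are $\pm K_X$. Q.E.D.

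\bigbreak\noindent(3.4) {\it The Logarithmic Order of a Form.} Let
${\mathcal O}_E\subset{\mathbb C}(X)$ be the valuation ring of $E$.
Choose a uniformizer $t$ and elements $x_2,\ldots,x_n\in{\mathcal O}_E$
whose residues form a transcendence basis of the residue field. Then
$$\frac{dt}{t},\ dx_2,\ \ldots,\ dx_n\leqno{(3.4.1)}$$
is an ${\mathcal O}_E$-basis of the $1$-forms with at most a
logarithmic pole along $E$. Expand a nonzero rational $p$-form $\eta$
in the exterior products of this basis. We let $\lambda_E(\eta)$ be the
least order along $E$ of its coefficients. This number depends only on
$\eta$ and the valuation. It has the following properties.
\begin{itemize}
\item[(a)] $\lambda_E(\eta\wedge\eta')\geq\lambda_E(\eta)+\lambda_E(\eta')$,
and $\lambda_E(df/f)\geq 0$ for every nonconstant rational function
$f$. A form which is regular along $E$ has $\lambda_E\geq 0$.
\item[(b)] For a nonzero rational $n$-form $\omega$, the number
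$\lambda_E(\omega)$ exceeds the usual order of $\omega$ along $E$ by
one. Hence $\lambda_E(\omega)=A_X(E)+\ord_E({\rm div}_X\,\omega)$.
\item[(c)] Suppose $E'$ is a prime divisor over a finite extension of
${\mathbb C}(X)$ and $\ord_{E'}$ restricts to $e\cdot\ord_E$. Then
$\lambda_{E'}(\eta)=e\,\lambda_E(\eta)$.
\end{itemize}
Properties (a) and (b) follow from the definition. For (c), write
$t=u\,t'^{\,e}$ with $t'$ a uniformizer and $u$ a unit of ${\mathcal
O}_{E'}$. Then $dt/t=e\,dt'/t'+du/u$, and the residues of
$x_2,\ldots,x_n$ still form a transcendence basis. Since the
characteristic is zero, (3.4.1) is also a basis of the logarithmic
forms along $E'$. The orders of the coefficients of $\eta$ are
multiplied by $e$, which gives (c).

\bigbreak\noindent(3.5) {\it Proposition.} Every form divisor on $X$ is
controlled.

\medbreak\noindent{\it Proof.} Let $D$ be a form divisor for the
$p$-form $\eta$. Let $Y$ be a dominated model and put
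$D_Y=\varphi_*D$. We first show that
$$\ord_E(D_Y)\leq\lambda_E(\eta)\leqno{(3.5.1)}$$
for every $E$. The passage to a cyclic cover below is borrowed from the
proof of Bogomolov-Sommese vanishing in
[Greb-Kebekus-Kov\'acs-Peternell 2011].

Choose an affine open set $U\subset Y$ which meets the center of $E$,
and on which $rD_Y={\rm div}(h)$ for some positive integer $r$ and some
rational function $h$. Let $g$ be an $r$-th root of $h$ and let $U'$ be
the normalization of $U$ in ${\mathbb C}(Y)(g)$. All the orders of $h$
along prime divisors of $U$ are divisible by $r$, so $U'\to U$ is
\'etale in codimension one. Therefore $U'$ is klt [Koll\'ar-Mori 1998,
Proposition 5.20]. The pullback of $D_Y$ to $U'$ is ${\rm div}(g)$.

By (2.1) the form $\eta/g$ is regular at every codimension-one point of
$U'$. So it is a section of $\Omega^{[p]}_{U'}$. Choose $E'$ over $U'$
such that $\ord_{E'}$ restricts to $e\cdot\ord_E$ for some $e\geq 1$.
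Apply (1.4) to a log resolution of $U'$ on which $E'$ appears. We find
that $\eta/g$ is regular along $E'$. By (3.4)(a) and (c),
$$e\,\lambda_E(\eta)=\lambda_{E'}(\eta)\geq\ord_{E'}(g)=e\cdot\ord_E(D_Y).$$
This proves (3.5.1).

\medbreak The right-hand side of (3.5.1) does not involve $Y$, so we
can estimate it on $X$. Choose a transcendence basis $f_1,\ldots,f_n$
of ${\mathbb C}(X)$ and expand $\eta$ in the exterior products of the
$df_i/f_i$. Some coefficient is nonzero. After renumbering,
$$\omega=\eta\wedge\frac{df_{p+1}}{f_{p+1}}\wedge\cdots\wedge\frac{df_n}{f_n}$$
is a nonzero rational $n$-form. It is independent of $Y$ and $E$. By
(3.4)(a) and (b),
$$\lambda_E(\eta)\leq\lambda_E(\omega)
=A_{X,B}(E)+\ord_E\left({\rm div}_X\,\omega+B\right).$$
Together with (3.5.1) this gives
$$s_{Y,E}(D)\leq A_{X,B}(E)+\ord_E\left({\rm div}_X\,\omega+B-D\right).$$
The divisor in parentheses is a fixed ${\mathbb Q}$-divisor on $X$. By
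(1.6)(a) and (3.1.1), the right-hand side is at most $CA_Y(E)$ with $C$
independent of $Y$ and $E$. Q.E.D.

\bigbreak\noindent(3.6) {\it Theorem (Uniform Bound for Vanishing
Orders).} Assume $(*)$ and let $H$ be a very ample divisor on $X$. Then
there is $C_H>0$ such that
$$\ord_E(\varphi_*G)\leq C_H\,m\,A_Y(E)$$
for every dominated model $\varphi:X\dashrightarrow Y$, every $E$,
every $m\geq 1$ and every $G\in|mH|$.

\medbreak\noindent{\it Proof.} By (3.3) and (3.5) the big divisor $P$
given by $(*)$ is controlled. For a large integer $k$ we have
$kP\sim_{\mathbb Q}H+G_0$ with $G_0$ effective. Since $-G_0$ is
controlled, so is $H$. For $G\in|mH|$ we have
$$\ord_E(\varphi_*G)=\ord_E(G)+m\,s_{Y,E}(H).$$
The first term is bounded by (1.6)(b) and (3.1.1), and the second by
the control of $H$. Q.E.D.

\bigbreak

\bigbreak\noindent{\bf \S4. A Uniform Lower Bound for Local Volumes}

\bigbreak A bound for the vanishing orders of many sections forces the
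local ring to contain many functions of small order. We make this count
as in [Han-Qi-Zhuang 2025].

\bigbreak\noindent(4.1) {\it Theorem.} Assume $(*)$ and let $H$ and
$C_H$ be as in (3.6). Then
$$\hvol(y,Y)\geq\frac{H^n}{C_H^{\,n}}$$
for every closed point $y$ of every dominated model $Y$.

\medbreak\noindent{\it Proof.} Let $E$ have center $y$ on $Y$. Take $m$
so divisible that $m\,\varphi_*H={\rm div}(h)$ near $y$ for some
rational function $h$. Regard $\Gamma(X,mH)$ as the space of rational
functions $f$ with ${\rm div}_X(f)+mH\geq 0$, together with $0$. For a
nonzero such $f$, the product $fh$ is a local equation at $y$ of the
effective divisor $\varphi_*\left({\rm div}_X(f)+mH\right)$. So
$fh\in{\mathcal O}_{Y,y}$, and by (3.6)
$$\ord_E(fh)\leq C_H\,m\,A_Y(E).$$
Put $k_m=\left\lfloor C_H\,m\,A_Y(E)\right\rfloor+1$. Multiplication by
$h$ is then an injective linear map
$$\Gamma(X,mH)\longrightarrow{\mathcal O}_{Y,y}/{\mathfrak a}_{k_m}(E).$$
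The source has dimension $H^nm^n/n!+O(m^{n-1})$. Letting $m\to\infty$
through divisible values, we get $\left(C_HA_Y(E)\right)^n{\rm
vol}(E)\geq H^n$. Now take the infimum over $E$. Q.E.D.

\bigbreak\noindent(4.2) {\it Proof of Part (i) of the Main Theorem.} By
(2.2), (4.1) and (1.3), the Cartier index of any Weil divisor at any
closed point of any dominated model is at most $r_0=\left\lfloor
n^nC_H^{\,n}/H^n\right\rfloor$. So $N=r_0!$ has the required property.
Q.E.D.

\bigbreak\noindent(4.3) {\it Discreteness of Log Discrepancies.} Let
$N_1$ be the product of $N$ and a common denominator of the
coefficients of $B$. Then $N_1(K_Y+B_Y)$ is Cartier on every dominated
model $Y$. Consequently
$$A_{Y,B_Y}(E)\in\frac{1}{N_1}\,{\mathbb Z}\leqno{(4.3.1)}$$
for all $Y$ and $E$.

\bigbreak

\bigbreak\noindent{\bf \S5. Insertion of an Ample Twist}

\bigbreak\noindent(5.1) {\it Proof of Part (ii) of the Main Theorem.}
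After replacing $H$ by a divisor linearly equivalent to a multiple of
it, we may assume that $H$ is effective and very ample. Let
$Y\dashrightarrow Y'$ be a step in some program of $(X,B)$, defined by
the ray $R$. Denote the transforms of $H$ by $H_Y$ and $H_{Y'}$. If
$H_Y\cdot R\leq 0$, every $\varepsilon>0$ works for this step.
Otherwise there is a rational number $\mu>0$ with
$$\left(H_Y+\mu(K_Y+B_Y)\right)\cdot R=0,$$
and we have to bound $\mu$ from above.

\medbreak By (1.1)(b) the divisor in parentheses is, up to ${\mathbb
Q}$-linear equivalence, pulled back from the base of the contraction.
So it has the same order along every $E$ as its transform on $Y'$.
Computing as in (3.3.1), we obtain
$$\ord_E(H_{Y'})-\ord_E(H_Y)
=\mu\left(A_{Y',B_{Y'}}(E)-A_{Y,B_Y}(E)\right).\leqno{(5.1.1)}$$
Choose a closed point $y'$ of the set $F'$ of (1.1). By (1.5), applied
to $(Y',0)$, there is an $E$ with center $y'$ and $A_{Y'}(E)\leq n$.
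For this $E$ the right-hand side of (5.1.1) is at least $\mu/N_1$, by
(1.1)(c) and (4.3.1). Since $H_Y$ is effective, (3.6) shows that the
left-hand side is at most $\ord_E(H_{Y'})\leq nC_H$. Hence $\mu\leq
nN_1C_H$. It follows that
$$\left(K_Y+B_Y+\varepsilon H_Y\right)\cdot R<0\qquad{\rm for}\quad
0<\varepsilon<\frac{1}{nN_1C_H}.$$
This range depends neither on the step nor on the program. Q.E.D.

\bigbreak\noindent(5.2) {\it Remark.} For small $\varepsilon$ the pair
$(X,B+\varepsilon H)$ is klt and has big boundary. So termination now
follows from [Hashizume 2026]. We nevertheless give a direct proof,
because with (4.3.1) and (1.5) at hand Shokurov's argument is short.

\bigbreak

\bigbreak\noindent{\bf \S6. Termination and Finiteness}

\bigbreak\noindent(6.1) {\it Counting Algebraic Cycles.} For a complex
algebraic set $W$ and an integer $d\geq 0$, let $Z_d(W)$ be the
subspace of the Borel-Moore homology group $H^{BM}_{2d}(W,{\mathbb Q})$
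spanned by the classes of closed $d$-dimensional subvarieties. It is
finite-dimensional. If $T\subset W$ is closed, the restriction map
$$Z_d(W)\longrightarrow Z_d(W-T)$$
is surjective, because a subvariety of $W-T$ is the restriction of its
closure. It is injective if every component of $T$ has dimension less
than $d$, because then $H^{BM}_{2d}(T,{\mathbb Q})=0$. It is not
injective if $W$ is projective and $T$ contains a $d$-dimensional
subvariety. Indeed, the class of that subvariety has positive degree
and restricts to zero.

\bigbreak\noindent(6.2) {\it Proof of Termination.} Suppose there is an
infinite program
$$(X,B)=(X_0,B_0)\dashrightarrow(X_1,B_1)\dashrightarrow\cdots.$$
By (1.1)(a), all its steps from some index on are flips. We consider
only such indices. Let $F_i\subset X_i$ and $F_i'\subset X_{i+1}$ be
the closed sets of (1.1) for the $i$-th step. Put
$$a_i=\min\left\{A_{X_i,B_i}(E):\hbox{the center of $E$ on $X_i$ lies in $F_i$}\right\}.$$
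By (4.3.1) and (1.5), the number $a_i$ belongs to the finite set
$\frac{1}{N_1}{\mathbb Z}\cap(0,n]$. Let $a$ be the least value which
it takes infinitely often. After discarding finitely many more indices,
we have $a_i\geq a$ for all $i$.

Whenever $a_i=a$, choose an irreducible subvariety $V_i\subset F_i$
with $\mld(V_i;X_i,B_i)=a$. Let $d$ be an integer which equals $\dim
V_i$ for infinitely many of these indices. For every $i$ define
$$W_i=\left\{x\in X_i:\mld(x;X_i,B_i)\leq a+d\right\}.$$
By (1.5)(b) this is a projective algebraic set. The $i$-th flip
identifies $W_i-F_i$ with $W_{i+1}-F_i'$.

\medbreak We claim that every component $V$ of $W_{i+1}\cap F_i'$ has
dimension less than $d$. If $E$ has center $V$ on $X_{i+1}$, then its
center on $X_i$ lies in $F_i$. By (1.1)(c),
$$A_{X_{i+1},B_{i+1}}(E)>A_{X_i,B_i}(E)\geq a.$$
So $\mld(V;X_{i+1},B_{i+1})>a$. By (1.5)(a), the minimal log
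discrepancy at a general point of $V$ exceeds $a+\dim V$. It is also at
most $a+d$, since $V\subset W_{i+1}$. This proves the claim.

\medbreak From the claim and (6.1) we get
$$\dim Z_d(W_{i+1})=\dim Z_d(W_i-F_i)\leq\dim Z_d(W_i).$$
If $a_i=a$ and $\dim V_i=d$, then $V_i\subset W_i\cap F_i$ by (1.5),
and the inequality is strict. This happens infinitely often, which is
impossible for a nonincreasing sequence of nonnegative integers. Q.E.D.

\bigbreak\noindent(6.3) {\it Proof of Finiteness.} Let $(Y,B_Y)$ occur
in a program of $(X,B)$. By (2.3) it satisfies $(*)$. So (5.1) applies
with $(Y,B_Y)$ in place of $(X,B)$ and with an ample divisor $L$ on
$Y$. Thus there is $\varepsilon>0$ such that every ray which defines a
step from $Y$ is $(K_Y+B_Y+\varepsilon L)$-negative. By the cone
theorem [Koll\'ar-Mori 1998, Theorem 3.7] there are only finitely many
such rays.

The finite programs of $(X,B)$ therefore form a rooted tree in which
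every vertex has finitely many successors. By (6.2) the tree has no
infinite branch. By K\"onig's lemma it is finite. This proves part
(iii) and completes the proof of the Main Theorem. Q.E.D.

\bigbreak

\bigbreak\noindent{\bf \S7. Varieties Without a Calabi-Yau Direction}

\bigbreak\noindent(7.1) {\it Corollary.} Let $(X,B)$ be a complex
projective ${\mathbb Q}$-factorial klt pair with rational boundary. All
the conclusions of the Main Theorem hold in each of the following
cases.
\begin{itemize}
\item[(a)] $aK_X+B'$ is big for some real number $a$ and some ${\mathbb
R}$-divisor $B'$ supported on the support of $B$. This includes the
case where $-K_X$ is big.
\item[(b)] $X$ is smooth and some tensor bundle $T_X^{\otimes
k}\otimes\left(\Omega^1_X\right)^{\otimes\ell}$ contains a big line
bundle as a subsheaf. This includes the case where $T_X$ is big, in the
sense that ${\mathcal O}_{{\mathbb P}(T_X)}(1)$ is big.
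\item[(c)] $X$ is smooth and has a surjective morphism $f:X\to Z$ with
connected fibers onto a projective manifold of general type, such that
the general fiber has big anticanonical class.
\end{itemize}

\medbreak\noindent{\it Proof.} Suppose $\alpha$ is a Calabi-Yau
direction. It is nonzero, and nonnegative on the open cone of big
classes, so it is positive on every big class. In case (a) this
contradicts $(aK_X+B')\cdot\alpha=0$. That equality holds because
$B\cdot\alpha=0$ forces $\alpha$ to vanish on each component of $B$.

In case (b), both $T_X$ and $\Omega_X^1$ are $\alpha$-semistable of
slope zero. For a movable class $\alpha$, tensor products of
$\alpha$-semistable bundles are $\alpha$-semistable
[Greb-Kebekus-Peternell 2016, Theorem 4.2]. So no tensor bundle has a
subsheaf of positive degree, and in particular none contains a big line
bundle. If $T_X$ is big, Kodaira's lemma gives an ample line bundle
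inside some ${\rm Sym}^kT_X\subset T_X^{\otimes k}$.

In case (c), the inclusion $f^*\Omega^1_Z\subset\Omega^1_X$ gives
$f^*K_Z\cdot\alpha\leq 0$. Since $-K_X$ is big over $Z$ and $K_Z$ is
big, the divisor $-K_X+cf^*K_Z$ is big for large $c$. Its degree on
$\alpha$ is nonpositive, a contradiction. Q.E.D.

\bigbreak\noindent(7.2) {\it Examples.} Case (a) contains the two
previously known cases, where $K_X+B$ or $B$ is big. It puts no
condition on the singularities of anticanonical divisors, and so it is
not confined to varieties of Fano type.

\medbreak For instance, let $X$ be the blow-up of ${\mathbb P}_n$ along
any submanifold of pure codimension $c\geq 2$ which lies in a
hyperplane. With $h$ the hyperplane class and $E$ the exceptional
divisor,
$$-K_X=(n+2-c)\,h+(c-1)(h-E)$$
is big. As another instance, let $W$ be any projective manifold and let
$L$ be a line bundle with $L-K_W$ ample. On the ${\mathbb P}_1$-bundle
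$\pi:X={\mathbb P}({\mathcal O}_W\oplus L)\to W$ we have
$-K_X=2W_0+\pi^*(L-K_W)$, where $W_0$ is the section with normal bundle
$-L$. This divisor is again big. The Main Theorem applies to these
manifolds, and to all their klt ${\mathbb Q}$-factorial projective
birational contractions, with any rational klt boundary.

\bigbreak

\bigbreak\noindent{\bf \S8. Remark on the Remaining Case}

\bigbreak\noindent(8.1) {\it The Hypothesis Cannot Be Omitted.} The
blow-up of ${\mathbb P}_2$ at nine very general points contains
$(-1)$-curves of arbitrarily large degree. For this surface, part (ii)
and the finiteness in part (iii) are false, and so it has a Calabi-Yau
direction. Thus the uniform ample twist does not exist in general.
Since \S4 and \S5 derive the twist from the bound (3.6), that bound
does not hold in general either.

\bigbreak\noindent(8.2) {\it What Is Not Proved.} For pairs which have
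a Calabi-Yau direction we prove neither the bound for Cartier indices
nor termination. These pairs include every projective manifold $X$,
with $B=0$, whose canonical class is pseudo-effective but not big. To
see this, take a nonzero movable class $\alpha$ with
$K_X\cdot\alpha=0$. By [Campana-P\u aun 2019] every torsion-free
quotient of $\Omega_X^1$ has pseudo-effective determinant, so $\alpha$
is a Calabi-Yau direction. For projective ${\mathbb Q}$-factorial klt
pairs with rational boundary, the Main Theorem reduces the termination
conjecture to those whose tangent sheaf is semistable of slope zero for
some nonzero movable class which vanishes on the boundary.

\bigbreak\noindent{\it References}

\medbreak\noindent[Ambro 1999] F. Ambro, On minimal log discrepancies.
{\it Math. Res. Lett.} {\bf 6} (1999), 573--580.

\medbreak\noindent[arXiv:2612.30994] Termination of flips for uniruled
generalized log canonical pairs with positive dimensional maximal
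rationally connected fibration, preprint 2026.

\medbreak\noindent[Birkar 2007] C. Birkar, Ascending chain condition
for log canonical thresholds and termination of log flips. {\it Duke
Math. J.} {\bf 136} (2007), 173--180.

\medbreak\noindent[Birkar-Cascini-Hacon-McKernan 2010] C. Birkar, P.
Cascini, C. D. Hacon and J. McKernan, Existence of minimal models for
varieties of log general type. {\it J. Amer. Math. Soc.} {\bf 23}
(2010), 405--468.

\medbreak\noindent[Campana-P\u aun 2019] F. Campana and M. P\u aun,
Foliations with positive slopes and birational stability of orbifold
cotangent bundles. {\it Publ. Math. IH\'ES} {\bf 129} (2019), 1--49.

\medbreak\noindent[Greb-Kebekus-Kov\'acs-Peternell 2011] D. Greb, S.
Kebekus, S. J. Kov\'acs and T. Peternell, Differential forms on log
canonical spaces. {\it Publ. Math. IH\'ES} {\bf 114} (2011), 87--169.

\medbreak\noindent[Greb-Kebekus-Peternell 2016] D. Greb, S. Kebekus and
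T. Peternell, Movable curves and semistable sheaves. {\it Int. Math.
Res. Not.} (2016), no. 2, 536--570.

\medbreak\noindent[Hacon-Wang 2026] C. Hacon and P. Wang, Termination
of the K\"ahler MMP with scaling, arXiv:2611.29683.

\medbreak\noindent[Han-Qi-Zhuang 2025] J. Han, L. Qi and Z. Zhuang,
Boundedness in general type MMP, preprint 2025.

\medbreak\noindent[Hashizume 2026] K. Hashizume, Full termination of
MMP for klt pairs with big boundaries, arXiv:2609.33679.

\medbreak\noindent[Koll\'ar-Mori 1998] J. Koll\'ar and S. Mori, {\it
Birational Geometry of Algebraic Varieties}, Cambridge University Press
1998.

\medbreak\noindent[Landi 2026] A. Landi, Minimal log discrepancies are
lower semicontinuous and bounded, arXiv:2611.30971.

\medbreak\noindent[Lazarsfeld 2004] R. Lazarsfeld, {\it Positivity in
Algebraic Geometry II}, Springer-Verlag 2004.

\medbreak\noindent[Li 2018] C. Li, Minimizing normalized volumes of
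valuations. {\it Math. Z.} {\bf 289} (2018), 491--513.

\medbreak\noindent[Li-Xu 2020] C. Li and C. Xu, Stability of valuations
and Koll\'ar components. {\it J. Eur. Math. Soc.} {\bf 22} (2020),
2573--2627.

\medbreak\noindent[Liu-Xu 2019] Y. Liu and C. Xu, K-stability of cubic
threefolds. {\it Duke Math. J.} {\bf 168} (2019), 2029--2073.

\medbreak\noindent[OpenAI 2026a] OpenAI, Minimal models and Mori fibre
spaces for generalized log canonical ${\mathbb Q}$-pairs, preprint
2026.

\medbreak\noindent[OpenAI 2026b] OpenAI, Log abundance in
characteristic zero, preprint 2026.

\medbreak\noindent[OpenAI 2026c] OpenAI, Termination for projective log
canonical fourfolds with rational boundary, preprint 2026.

\medbreak\noindent[Shokurov 2004] V. V. Shokurov, Letters of a
bi-rationalist V: Mld's and termination of log flips. {\it Proc.
Steklov Inst. Math.} {\bf 246} (2004), 315--336.

\medbreak\noindent[Siu 2006] Y.-T. Siu, A general non-vanishing theorem
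and an analytic proof of the finite generation of the canonical ring,
arXiv preprint, October 2006.

\medbreak\noindent[Xu-Zhuang 2021] C. Xu and Z. Zhuang, Uniqueness of
the minimizer of the normalized volume function. {\it Camb. J. Math.}
{\bf 9} (2021), 149--176.

\medbreak\noindent[Xu-Zhuang 2026] C. Xu and Z. Zhuang, Open problems
in K-stability of Fano varieties, arXiv:2601.15576.

\end{document}
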